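\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\theoremstyle{definition}
\newtheorem{Condition}{Condition}
\newtheorem{Example}{Example}

\def\R{\mathbb{R}}
\def\mE{\mathcal{E}}

\title{Maximal functions over polydiscs: polynomial growth and a power saving in the weak type $(1,1)$ constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How the weak type $(1,1)$ constant of the centered Hardy--Littlewood maximal operator depends on the dimension is a basic question in high-dimensional harmonic analysis. Stein and Str\"omberg bounded it by $Cd\log d$ for every symmetric convex body in $\R^d$. For products of Euclidean balls, such as the polydisc in $\mathbb{C}^n$, the $L^p$ norms are bounded independently of the dimension for every $p>1$, but it has not been known whether the weak type constant is bounded, or whether the Stein--Str\"omberg bound can be improved. We answer both questions for products of $n$ balls of a fixed dimension $m\ge2$. We first show that the constant is at least $n^{1/2-o(1)}$. We then show that it is at most a constant times $n^{5/6}(\log n)^3$ for the polydisc, and $n^{3/4}(\log n)^3$ when $m\ge3$. A power saving holds more generally for the $n$-fold product of any symmetric body of dimension at least two whose modulus of convexity is of power type. The upper bounds rest on a quadratic variation estimate for truncated averages, and use no comparison with a semigroup.
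\end{abstract}

\section{Introduction}

Maximal inequalities are the main tool for proving that local averages converge almost everywhere, and their constants carry geometric information about the averaging sets. For a symmetric convex body $K\subset\R^d$, the centered maximal operator and its weak type $(1,1)$ constant are
\[
M_Kf(x)=\sup_{r>0}\frac1{|rK|}\int_{x+rK}|f|,\qquad
\Theta(K)=\sup_{f\ne0,\ \lambda>0}\frac{\lambda\,|\{M_Kf>\lambda\}|}{\|f\|_1}.
\]
Covering arguments of Vitali type bound $\Theta(K)$ exponentially in $d$, and a large literature has sought the true dependence on the dimension.

Most of the progress concerns $L^p$ with $p>1$. \citet{stein1982} proved dimension-free bounds for Euclidean balls, and \citet{bourgain1986} and \citet{carbery1986} proved them for all symmetric convex bodies when $p>3/2$. The full range $p>1$ was reached by \citet{muller1990} for $\ell^q$ balls with $q<\infty$, by \citet{bourgain2014} for cubes, and by \citet{sommer2017} for products of Euclidean balls. A recent preprint \citep{unconditional2026} treats unconditional bodies.

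Much less is known at the endpoint. \citet{stein1983} proved that $\Theta(K)\le Cd\log d$ for every $K$. \citet{naor2010} extended this bound to a class of metric measure spaces and showed that it is sharp in that class. For Euclidean balls, \citet{stein1983} obtained $O(d)$, which \citet{spector2026} improved to $O(\sqrt d\log d)$. Both arguments dominate the ball averages pointwise by means of the heat semigroup. In the other direction, \citet{aldaz2011} showed that the constants for cubes tend to infinity. \citet{aubrun2009} gave the lower bound $(\log d)^{1-o(1)}$, and \citet{iakovlev2013} raised it to $cd^{1/4}$. These three works test the inequality on the integer lattice, for which the number of points in a cube is a product over the coordinates.

Neither line of work covers the products of many Euclidean balls considered by \citet{sommer2017}. The simplest of these bodies is the polydisc, the unit ball of the complex space $\ell_\infty^n$. Dominating each factor by a Gaussian costs a constant that is exponential in $n$, and the lattice computations are specific to intervals. To our knowledge, the best available upper bound for these bodies is $Cd\log d$, and no lower bound tending to infinity has been proved.

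In this paper, we show that their weak type constants grow polynomially, with an exponent strictly between zero and one. Let $B_m$ be the Euclidean unit ball of $\R^m$, where $m\ge2$ is fixed, and let $B_m^n$ be its $n$-fold product. We prove that, for every $\epsilon>0$ and $n\ge2$,
\begin{equation}\label{eq-main}
c_{m,\epsilon}\,n^{1/2-\epsilon}\ \le\ \Theta(B_m^n)\ \le\ C_m\,n^{\gamma_m}(\log n)^3,
\qquad
\gamma_m=\begin{cases}5/6,&m=2,\\ 3/4,&m\ge3.\end{cases}
\end{equation}
For the lower bound, we combine point masses in some factors with oscillating densities in the others, so that the typical size of the averages barely changes with the radius. For the upper bound, we split the derivative of the averages with respect to the radius into two parts. One is a sum of $n$ centered independent terms and has square-root cancellation. The other has a favorable sign after truncation, up to an error caused by translates of the factor that overlap from opposite sides. Curvature makes this error small. The same argument gives a power saving for all factors of dimension at least two that are uniformly convex of power type. We do not determine the exact exponent in \eqref{eq-main}, and our upper bound does not apply to the real cube.

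Section~\ref{sec-lower} proves the lower bound. Section~\ref{sec-variation} introduces the decomposition, states a geometric condition with two examples, and gives the quadratic variation estimate. Section~\ref{sec-upper} deduces the upper bound, and Section~\ref{sec-discussion} discusses what remains open. The proofs for Sections~\ref{sec-variation} and~\ref{sec-upper} are in Appendix~\ref{sec-details}.

\section{Lower Bound with Product Measures}\label{sec-lower}

Let $B\subset\R^m$ be a symmetric convex body with norm $\|\cdot\|$, and let $d=mn$. We write $x=(x_1,\ldots,x_n)\in\R^d$ and call $x_b\in\R^m$ the $b$th block of $x$. Let $k_r$ be the uniform probability density on $rB$, and let $K_r=k_r^{\otimes n}$. Then $M_{B^n}f=\sup_{r>0}K_r*|f|$. Throughout, $I(\cdot)$ denotes an indicator, and $c,C$ are positive constants that may depend on $B$ but never on $n$.

In this section, $B=B_m$. Consider a periodic measure $\nu$ on $\R^m$ with mean density one. The function $k_r*\nu$ is a probability density with respect to normalized Lebesgue measure on a period cell. We denote by $\ell_\nu(r)$ the mean of $(k_r*\nu)\log(k_r*\nu)$ over the cell. We use two kinds of measures, always with $r\in[1,2]$.

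The \emph{point measure} $\nu_0$ puts mass $10^m$ at each point of $10\mathbb{Z}^m$. On the cell $[-5,5)^m$, the function $k_r*\nu_0$ equals $10^m/|rB|$ on $rB$ and vanishes elsewhere. Hence $\ell_{\nu_0}(r)=\ell_{\nu_0}(1)-m\log r$.

A \emph{cosine measure} has density $1+\eta\cos(\xi s)$, where $s$ is the first coordinate, $\xi>0$ and $0<\eta\le1/2$. For such a measure,
\[
k_r*\nu=1+\eta\,j(r\xi)\cos(\xi s)\in[1/2,3/2],\qquad \ell_\nu(r)=Q\{\eta\,j(r\xi)\},
\]
where $j(t)=\Gamma(m/2+1)(2/t)^{m/2}J_{m/2}(t)$ and
\[
Q(t)=\frac1{2\pi}\int_0^{2\pi}(1+t\cos s)\log(1+t\cos s)\,ds=\frac{t^2}4+O(t^4).
\]
The function $Q$ is analytic on $(-1,1)$.

Because the Bessel function oscillates, cosine measures can offset the decrease of $\ell_{\nu_0}$ to any finite order. This yields the following theorem, which shows that the dimension-free bounds of \citet{sommer2017} fail at $p=1$. As in \citet{aldaz2011}, \citet{aubrun2009} and \citet{iakovlev2013}, the test measure is periodic and its blocks are treated as independent random variables.

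\begin{theorem}\label{thm-lower}
For every $m\ge2$ and $\epsilon>0$, there is $c_{m,\epsilon}>0$ such that
$\Theta(B_m^n)\ge c_{m,\epsilon}\,n^{1/2-\epsilon}$ for all $n$.
\end{theorem}

\begin{proof}
Fix a positive integer $k$ with $1/(2k+2)\le\epsilon$. Constants in this proof may depend on $k$. Since $\Theta\ge1$, we may assume that $n$ is large.

We first show that the vectors $(\ell_\nu'(1),\ldots,\ell_\nu^{(k)}(1))$, with $\nu$ a cosine measure, generate all of $\R^k$ as a convex cone. If not, they lie in a closed half-space through the origin. There is then a nonzero vector $(c_1,\ldots,c_k)$ with $\sum_ic_i\ell_\nu^{(i)}(1)\ge0$ for every cosine measure. Dividing by $\eta^2$ and letting $\eta\to0$ gives
\begin{equation}\label{eq-sign}
\sum_{i=1}^kc_i\,\xi^i\,(j^2)^{(i)}(\xi)\ge0\qquad\text{for all }\xi>0.
\end{equation}
The large-argument expansions of $J_{m/2}$ and its derivatives \citep[Chapter VII]{watson1944} give
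\[
j^{(i)}(t)=\alpha_m t^{-(m+1)/2}\{\cos(t-\theta_m+i\pi/2)+O(1/t)\},\qquad i\ge0,
\]
with $\alpha_m>0$ and $\theta_m=(m+1)\pi/4$. By the Leibniz rule,
\[
(j^2)^{(i)}(t)=\alpha_m^2t^{-m-1}\{2^{i-1}\cos(2t-2\theta_m+i\pi/2)+O(1/t)\},\qquad i\ge1.
\]
Let $p$ be the largest index with $c_p\ne0$. After multiplication by $\xi^{m+1-p}$, the left side of \eqref{eq-sign} is a nonzero multiple of $\cos(2\xi-2\theta_m+p\pi/2)$ plus $O(1/\xi)$. It therefore takes negative values, which is a contradiction.

Consequently, there are cosine measures $\nu_1,\ldots,\nu_L$ and weights $a_1,\ldots,a_L\ge0$ such that the first $k$ derivatives of $\ell_{\nu_0}+\sum_la_l\ell_{\nu_l}$ vanish at $r=1$. Let $n_0=\lfloor n/(1+\sum_la_l)\rfloor$. Let $\mu$ be the product measure whose first $n_0$ factors are $\nu_0$, which has $\lfloor a_ln_0\rfloor$ factors equal to $\nu_l$ for each $l$, and whose remaining factors are Lebesgue measure. Put $g_r=K_r*\mu$. Let $P$ be normalized Lebesgue measure on the product of the period cells, and let $P_r$ be the probability measure $g_r\,dP$.

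Under $P_r$, the blocks are independent. The mean $\ell(r)$ of $\log g_r$ is the sum of $\ell_\nu(r)$ over the $n$ factors, and the variance of $\log g_r$ is at most $n$. Let $\Delta=n^{-1/(2k+2)}$. Taylor's formula gives
\[
|\ell(r)-\ell(1)|\le C(n\Delta^{k+1}+1)\le C\sqrt n,\qquad 1\le r\le1+\Delta.
\]
For these $r$, Chebyshev's inequality yields
\begin{equation}\label{eq-typical}
P_r\big\{|\log g_r-\ell(1)|\le C\sqrt n\big\}\ge3/4.
\end{equation}

Now let $r_i=1+i/n$, and for $1\le i\le\lfloor n\Delta\rfloor$ define
\[
S_i=\Big\{x:\ r_{i-1}<\max_{b\le n_0}\|x_b\|\le r_i\Big\}.
\]
These sets are disjoint, and $P_{r_i}(S_i)=1-(r_{i-1}/r_i)^{mn_0}\ge c$. The first $n_0$ blocks contribute a constant to $\log g_{r_i}$, almost surely under $P_{r_i}$. Hence $S_i$ is independent of the event in \eqref{eq-typical}. Summing over $i$ and applying the pigeonhole principle to $O(\sqrt n)$ unit intervals, we find an integer $t$ such that
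\[
\sum_iP_{r_i}\big(S_i\cap\{e^t<g_{r_i}\le e^{t+1}\}\big)\ge c\sqrt n\,\Delta.
\]
On the $i$th of these sets, $dP_{r_i}\le e^{t+1}dP$. Therefore
\begin{equation}\label{eq-periodic}
e^t\,P\Big(\max_ig_{r_i}>e^t\Big)\ge c\sqrt n\,\Delta\ge c\,n^{1/2-\epsilon}.
\end{equation}

It remains to bound the left side of \eqref{eq-periodic} by $\Theta(B_m^n)$. For a finite set of radii, the weak type inequality extends to finite measures by mollification, since each mollified average converges in $L^1$. We apply it to the restriction of $\mu$ to a box made of $T^d$ period cells. The mass of this restriction equals the volume of the box, and its averages agree with $g_{r_i}$ in the box, except within a bounded distance of the boundary. Letting $T\to\infty$ finishes the proof.
\end{proof}

\section{Quadratic Variation of Truncated Averages}\label{sec-variation}

\subsection{Decomposition of the radial derivative}\label{sec-decomposition}

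We return to a general symmetric convex body $B$. Let $f\in C_c^\infty(\R^d)$ be nonnegative, and put $g_r=K_r*f$ for $r\in[1,2]$. Let $\kappa$ be the cone measure on $\partial B$, that is, the law of $U/\|U\|$ for $U$ uniform on $B$. Let $\sigma_r$ be the law of $r\omega$ for $\omega\sim\kappa$. Integration in polar coordinates gives $\partial_rk_r=(m/r)(\sigma_r-k_r)$ in the sense of distributions. Hence
\begin{equation}\label{eq-derivative}
\partial_rg_r=\frac mr\sum_{b=1}^n\Big\{k_r^{\otimes(b-1)}\otimes(\sigma_r-k_r)\otimes k_r^{\otimes(n-b)}\Big\}*f.
\end{equation}
The $n$ boundary measures in this sum are mutually singular, so its total variation is of order $n$. To create cancellation, we replace $\sigma_r$ by a measure on a shell inside $rB$.

Fix $H\in(0,1/4]$ and let $A_r=\{y:(1-H)r\le\|y\|\le r\}$. Let $Y'$ be uniform on $A_r$, and let $Y=rY'/\|Y'\|$, so that $Y\sim\sigma_r$. Independently, draw $U\sim K_r$ and a uniform index $b\in\{1,\ldots,n\}$. Let $W$ and $W'$ be obtained from $U$ by replacing its $b$th block with $Y$ and $Y'$, respectively. For a bounded function $\phi$ of two points of $\R^d$, we write
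\[
\mE_r\{\phi(X,X')\}=\int f(a)\,E\{\phi(a+W,a+W')\}\,da.
\]
Thus $X$ is a boundary point of $a+rB^n$, and $X'$ is obtained from $X$ by moving one block slightly inward.

The density of $Y'$ is $k_r\,I(\cdot\in A_r)/\alpha$, where $\alpha=1-(1-H)^m\ge H$. Adding and subtracting this density in \eqref{eq-derivative} gives, for every bounded continuous $F$,
\[
\int F\,\partial_rg_r=\frac{mn}r\,\mE_r\{F(X)-F(X')\}+\frac mr\int F\,(T_r*f),
\]
where
\[
T_r(u)=K_r(u)\sum_{b=1}^n\Big\{\frac{I(u_b\in A_r)}\alpha-1\Big\}.
\]
Under $K_r$, the $n$ summands are independent and centered, with variance at most $1/\alpha$. Thus $\|T_r\|_1\le\sqrt{n/H}$. For $|F|\le1$, we obtain
\begin{equation}\label{eq-decomposition}
\Big|\int F\,\partial_rg_r-\frac{mn}r\,\mE_r\{F(X)-F(X')\}\Big|\le m\sqrt{n/H}\,\|f\|_1.
\end{equation}

\subsection{A geometric condition on the factor}

Moving from $X$ to $X'$ may increase an average of $f$ or decrease it. A decrease occurs only if the moving block leaves a dilated copy of $B$ centered at some other part of the mass. The following condition says that this is rare for each such copy.

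\begin{Condition}\label{cond-exit}
There are $\beta\in(0,1]$ and $C_0<\infty$ such that, for all $z\in\R^m$, $r,R\in[1,2]$ and $H\in(0,1/4]$,
\[
\kappa\big\{\omega:\ r\omega\in z+RB,\ \ (1-H)r\omega\notin z+RB\big\}\le C_0H^\beta.
\]
\end{Condition}

The condition is one-sided. A point that moves inward can \emph{enter} $z+RB$ for every $\omega$, for instance when $z=0$ and $R$ is slightly less than $r$. The two examples below are proved in Appendix~\ref{sec-examples}.

\begin{Example}\label{ex-ball}
The Euclidean ball $B_m$ satisfies Condition~\ref{cond-exit} with $\beta=1/2$ if $m=2$, and with $\beta=1$ if $m\ge3$.
\end{Example}

\begin{Example}\label{ex-convex}
Suppose that $m\ge2$ and that $B$ is uniformly convex of power type $q\ge2$, that is,
\begin{equation}\label{eq-modulus}
1-\|(x+y)/2\|\ge c\,\|x-y\|^q\qquad\text{whenever }\|x\|=\|y\|=1.
\end{equation}
Then Condition~\ref{cond-exit} holds with $\beta=1/q$. This includes the unit ball of $\ell_p^m$ for $1<p<\infty$, with $q=\max(2,p)$ \citep{hanner1956}.
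\end{Example}

\begin{Remark}\label{rem-cube}
Condition~\ref{cond-exit} fails for $B=[-1,1]$. If $z=r+R$, the set in the condition contains $\omega=1$ for every $H$, and so has measure $1/2$. This is the only step of our upper bound that is unavailable for the real cube.
\end{Remark}

\subsection{The variation estimate}

A weak type inequality at height one is unaffected by the size of $g_r$ above that height. We therefore truncate. Let
\[
w(t)=\min(t,1),\qquad \psi(t)=\int_0^t\{1-w(s)\}\,ds,\qquad u_r=\psi(g_r).
\]
The function $\psi$ is continuously differentiable, nondecreasing and $1$-Lipschitz on $[0,\infty)$. It satisfies $0\le\psi(t)\le\min(t,1/2)$, and $\psi(t)=1/2$ for $t\ge1$. Define
\begin{equation}\label{eq-gamma}
\gamma=\frac{2+\beta}{2+2\beta}<1.
\end{equation}
The next theorem is our main estimate. With $n$ in place of $n^\gamma$, it would follow directly from \eqref{eq-derivative}.

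\begin{theorem}\label{thm-variation}
Assume Condition~\ref{cond-exit}. For every nonnegative $f\in C_c^\infty(\R^d)$ and all radii $1\le r_0<r_1<\cdots<r_N\le2$,
\[
\sum_{i=1}^N\|u_{r_i}-u_{r_{i-1}}\|_2^2\le C\,n^\gamma\,\|f\|_1,
\]
where $C$ depends only on $B$, $\beta$ and $C_0$.
\end{theorem}

\begin{Remark}
Condition~\ref{cond-exit} controls only the decreases of an average under the inward move. The increases can be large at a given radius. By \eqref{eq-decomposition}, however, they make $\int u_r$ grow, and this integral never exceeds $\|f\|_1$. They are therefore controlled after integration in $r$.
\end{Remark}

\section{Weak Type Upper Bound}\label{sec-upper}

Theorem~\ref{thm-variation} holds uniformly over partitions of $[1,2]$. The dyadic chaining argument of Rademacher and Menshov turns it into a maximal inequality for $r\in[1,2]$, at a cost of two logarithms. The localization theorem of \citet{naor2010} then gives all radii at a cost of one more. We obtain the following theorem, which together with Theorem~\ref{thm-lower} proves \eqref{eq-main}.

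\begin{theorem}\label{thm-upper}
Assume Condition~\ref{cond-exit}, and let $\gamma$ be given by \eqref{eq-gamma}. For all $n\ge2$,
\[
\Theta(B^n)\le C\,n^\gamma(\log n)^3,
\]
where $C$ does not depend on $n$. In particular, one may take
\begin{itemize}
\item[(a)] $\gamma=5/6$ for the polydisc $B_2^n$;
\item[(b)] $\gamma=3/4$ for $B_m^n$ with $m\ge3$;
\item[(c)] $\gamma=1-1/(2q+2)$ if $m\ge2$ and $B$ is uniformly convex of power type $q$.
\end{itemize}
\end{theorem}

\begin{Remark}
The proof shows that any exponent $\gamma\ge0$ that is valid in Theorem~\ref{thm-variation} is valid in Theorem~\ref{thm-upper}. By Theorem~\ref{thm-lower}, the exponent in Theorem~\ref{thm-variation} cannot be lowered below $1/2$ for Euclidean factors.
\end{Remark}

\section{Discussion}\label{sec-discussion}

We have shown that, for products of Euclidean balls of a fixed dimension $m\ge2$, the weak type $(1,1)$ constant grows at least like $n^{1/2-o(1)}$, and that it is smaller than the Stein--Str\"omberg bound by a power of $n$. Both conclusions come from the independence of the blocks. In the lower bound, independence confines the logarithm of a typical average to a window of length $O(\sqrt n)$. In the upper bound, it gives the cancellation in $T_r$.

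Three questions remain. The first is the exact exponent. If the shell width $H$ could be kept constant, \eqref{eq-decomposition} would lead to the exponent $1/2$, but our bound on the decreases forces $H$ to shrink with $n$. The second concerns factors whose dimension grows with $n$, for which our constants deteriorate exponentially in $m$. The third is the real cube. In view of Remark~\ref{rem-cube}, our argument would give a power saving there if the failure of Condition~\ref{cond-exit} could be offset by averaging over the radius. We have not been able to prove this.

\appendix

\section{Technical Details of the Examples and Theorems}\label{sec-details}

\subsection{Proof of Examples \ref{ex-ball} and \ref{ex-convex}}\label{sec-examples}

Let $\Omega$ denote the set of $\omega$ in Condition~\ref{cond-exit}, which we may assume to be nonempty. Put $\rho=(1-H)r$.

\subsubsection{Proof of Example \ref{ex-ball}}

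For $\omega\in\Omega$,
\[
0<\|z-\rho\omega\|^2-\|z-r\omega\|^2=(r-\rho)\{2\langle z,\omega\rangle-r-\rho\}.
\]
Hence $\|z\|\ge\langle z,\omega\rangle>1/2$. Since $r-\rho\le2H$, we also have $R-2H\le\|z-r\omega\|\le R$. Squaring shows that $\langle z/\|z\|,\omega\rangle$ lies in an interval of length at most $8H$ that does not depend on $\omega$. Under $\kappa$, this inner product has density proportional to $(1-t^2)^{(m-3)/2}$ on $(-1,1)$. The interval therefore has probability at most $CH$ if $m\ge3$, and at most $C\sqrt H$ if $m=2$. \qed

\subsubsection{Proof of Example \ref{ex-convex}}

Let $D=z+RB$. Since $\Omega$ is nonempty and $D$ is convex, $0\notin D$. On the convex cone $\bigcup_{s>0}sD$, define
\[
h(\theta)=\max\{s>0:\theta\in sD\},\qquad \varphi(\theta)=\|\theta\|/r-h(\theta).
\]
The function $h$ is positively homogeneous. It is concave because $sD+s'D=(s+s')D$. Hence $\varphi$ is convex. If $\omega\in\Omega$, convexity of $D$ gives $1/r\le h(\omega)<1/\rho$. It follows that
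\begin{equation}\label{eq-strip}
-2H\|\theta\|\le\varphi(\theta)\le0\qquad\text{whenever }\theta/\|\theta\|\in\Omega.
\end{equation}

We parametrize $\partial B$ by the facets of $[-1,1]^m$ through $\theta\mapsto\theta/\|\theta\|$. On each facet, this map is bi-Lipschitz, $\|\theta\|$ is bounded above and away from zero, and $\kappa$ corresponds to a density proportional to $\|\theta\|^{-m}$. By \eqref{eq-strip}, it suffices to bound the Lebesgue measure of $\{-CH\le\varphi\le0\}$ in one facet.

Let $\theta_1,\theta_2$ lie in the facet, with $\|\theta_1\|\le\|\theta_2\|$, and put $\omega_i=\theta_i/\|\theta_i\|$. Then
\[
\theta_1+\theta_2=\|\theta_1\|(\omega_1+\omega_2)+(\|\theta_2\|-\|\theta_1\|)\,\omega_2.
\]
By \eqref{eq-modulus}, $\|\theta_1+\theta_2\|\le\|\theta_1\|+\|\theta_2\|-c\|\theta_1-\theta_2\|^q$. If both points are in the domain of $\varphi$, the concavity of $h$ then gives
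\begin{equation}\label{eq-midpoint}
\frac{\varphi(\theta_1)+\varphi(\theta_2)}2-\varphi\Big(\frac{\theta_1+\theta_2}2\Big)\ge c\,\|\theta_1-\theta_2\|^q.
\end{equation}
Since $\varphi$ is convex, the set $\{-CH\le\varphi\le0\}$ meets each line in the facet in at most two intervals. For two points of the same interval, the left side of \eqref{eq-midpoint} is at most $CH$. Each interval thus has length at most $CH^{1/q}$. The facet has dimension $m-1\ge1$, so Fubini's theorem gives $\kappa(\Omega)\le CH^{1/q}$. \qed

\subsection{Preliminaries for Theorem \ref{thm-variation}}

We first pass from one copy of $B$ to arbitrary measures in a single block. For a finite measure $\nu$ on $\R^m$, we use the pointwise definition $k_r*\nu(x)=\nu(x+rB)/|rB|$. The vectors $Y$ and $Y'$ are those of Section~\ref{sec-decomposition}, at radius $r$.

\begin{lemma}\label{lem-block}
Assume Condition~\ref{cond-exit}. Let $r,R\in[1,2]$, and let $\nu,\widetilde\nu$ be finite positive measures on $\R^m$. Put $G=k_r*\nu$ and $\widetilde G=k_R*\widetilde\nu$. Then
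\begin{multline*}
\int E\Big[I\{G(a+Y')\le1\}\,\min\big\{1,\big(\widetilde G(a+Y)-\widetilde G(a+Y')\big)_+\big\}\Big]\,\nu(da)\\
\le CH^{\beta/2}\{\nu(\R^m)+\widetilde\nu(\R^m)\}.
\end{multline*}
\end{lemma}

\begin{proof}
Partition $\R^m$ into congruent half-open cubes, of a size depending only on $B$, such that every point of a cube is within distance $1/20$ of its center in the norm $\|\cdot\|$. Write $S\sim S'$ if the cubes $S$ and $S'$ are within distance $4$ of each other. Each cube has at most $C$ such neighbors. Let
\[
Z_a=\{a':\ \|a'-a-Y\|\le R<\|a'-a-Y'\|\}.
\]
Then $\widetilde G(a+Y)-\widetilde G(a+Y')\le\widetilde\nu(Z_a)/|B|$, and $Z_a\subset a+4B$. Since $t\mapsto\min(1,t)$ is subadditive on $[0,\infty)$, the integral in the lemma is at most $\sum_{S\sim S'}\mathcal J(S,S')$, where
\[
\mathcal J(S,S')=\int_SE\Big[I\{G(a+Y')\le1\}\,\min\big\{1,\widetilde\nu(Z_a\cap S')/|B|\big\}\Big]\,\nu(da).
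\]
We bound this quantity in two ways.

For the first bound, write $Y=r\omega$. If $a'\in Z_a$, convexity shows that $\omega$ belongs to the set in Condition~\ref{cond-exit} with $z=a'-a$. By Fubini's theorem,
\begin{equation}\label{eq-light}
\mathcal J(S,S')\le CH^\beta\,\nu(S)\,\widetilde\nu(S').
\end{equation}

For the second bound, we replace the minimum by one and use that $Y'$ is uniform on $A_r$:
\begin{equation}\label{eq-shell}
\mathcal J(S,S')\le\frac1{|A_r|}\int I\{G(x)\le1\}\ \nu\{a\in S:\ x-a\in A_r\}\,dx.
\end{equation}
Let $x_S$ be the center of $S$, and write $x=x_S+t\theta$ with $\|\theta\|=1$. The integrand vanishes unless $t\in[1/2,3]$. Fix $\theta$. For $a\in S$, the convex function $t\mapsto\|x_S+t\theta-a\|$ is at most $1/20$ at $t=0$, and is at least $t-1/20$ for all $t\ge0$. Its slope on $[1/2,\infty)$ is therefore at least $4/5$. Hence
\[
N(t)=\nu\{a\in S:\ \|x_S+t\theta-a\|\le r\}
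\]
is nonincreasing on $[1/2,\infty)$. Moreover, if $x-a\in A_r$, then
\[
\|x_S+(t+3H)\theta-a\|\ge(1-H)r+12H/5>r.
\]
Thus $\nu\{a\in S:x-a\in A_r\}\le N(t)-N(t+3H)$. If also $G(x)\le1$, then $N(t)\le|2B|$. With $\bar N=\min(N,|2B|)$, the integrand in \eqref{eq-shell} is consequently at most $\bar N(t)-\bar N(t+3H)$. This difference is nonnegative, and
\[
\int_{1/2}^3\{\bar N(t)-\bar N(t+3H)\}\,dt\le3H\,|2B|.
\]
Since $dx=m|B|\,t^{m-1}\,dt\,\kappa(d\theta)$ and $|A_r|\ge H|B|$, we conclude that
\begin{equation}\label{eq-heavy}
\mathcal J(S,S')\le C.
\end{equation}

The geometric mean of \eqref{eq-light} and \eqref{eq-heavy} gives
\[
\mathcal J(S,S')\le CH^{\beta/2}\{\nu(S)\widetilde\nu(S')\}^{1/2}\le CH^{\beta/2}\{\nu(S)+\widetilde\nu(S')\}.
\]
Summing over $S\sim S'$ proves the lemma.
\end{proof}

The bound in Lemma~\ref{lem-block} is linear in the two masses. It can therefore be integrated over the other $n-1$ blocks at no cost in $n$.

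\begin{lemma}\label{lem-exit}
Assume Condition~\ref{cond-exit}. For $r,R\in[1,2]$, let
\[
D_{r,R}=I\{g_r(X')\le1\}\,\min\big\{1,\big(g_R(X)-g_R(X')\big)_+\big\}.
\]
Then $\mE_r(D_{r,R})\le CH^{\beta/2}\|f\|_1$.
\end{lemma}

\begin{proof}
Condition on the index $b$. Write points of $\R^d$ as $(x,y)$, where $x\in\R^m$ is the $b$th block. For $s\in\{r,R\}$, let $\nu_{s,y}$ be the measure on $\R^m$ with density
\[
a\mapsto\int f(a,y-v)\,k_s^{\otimes(n-1)}(v)\,dv.
\]
Then $g_s(\cdot,y)=k_s*\nu_{s,y}$ and $\int\nu_{s,y}(\R^m)\,dy=\|f\|_1$. A change of variables shows that, given $b$, the quantity $\mE_r\{\phi(X,X')\}$ equals
\[
\iint E\big[\phi\big((a+Y,y),(a+Y',y)\big)\big]\,\nu_{r,y}(da)\,dy.
\]
Apply Lemma~\ref{lem-block} with $\nu=\nu_{r,y}$ and $\widetilde\nu=\nu_{R,y}$, integrate over $y$, and average over $b$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-variation}}

Choose $H=n^{-1/(1+\beta)}/4$. By \eqref{eq-gamma},
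\begin{equation}\label{eq-balance}
nH^{\beta/2}+\sqrt{n/H}\le Cn^\gamma.
\end{equation}
The function $(r,x)\mapsto g_r(x)$ is smooth, and its support in $x$ lies in a fixed compact set for $r\in[1,2]$. We may therefore differentiate under the integrals below.

We first bound the increases under the inward move. Let
\[
\delta_r=w\{g_r(X')\}-w\{g_r(X)\},\qquad V(r)=\frac{mn}r\,\mE_r\{(\delta_r)_+\}.
\]
Applying \eqref{eq-decomposition} with $F=\psi'(g_r)=1-w(g_r)$ gives
\[
\frac{mn}r\,\mE_r(\delta_r)\le\frac d{dr}\int u_r+m\sqrt{n/H}\,\|f\|_1.
\]
By the definition of $w$, we have $(-\delta_r)_+\le D_{r,r}$, so that $(\delta_r)_+\le\delta_r+D_{r,r}$. Lemma~\ref{lem-exit} and \eqref{eq-balance} now give
\[
V(r)\le\frac d{dr}\int u_r+Cn^\gamma\|f\|_1.
\]
Since $0\le\int u_r\le\int g_r=\|f\|_1$, it follows that
\begin{equation}\label{eq-gain}
\int_1^2V(r)\,dr\le Cn^\gamma\|f\|_1.
\end{equation}

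We next compare two radii. Fix $R\in[1,2]$, and apply \eqref{eq-decomposition} with $F=\{1-w(g_r)\}u_R$. For this function,
\[
F(X)-F(X')=u_R(X)\,\delta_r+\big[1-w\{g_r(X')\}\big]\{u_R(X)-u_R(X')\}.
\]
The first term is at most $(\delta_r)_+$, because $0\le u_R\le1/2$. The second is at most $D_{r,R}$, because $0\le1-w(t)\le I(t\le1)$ and $\psi$ is nondecreasing and $1$-Lipschitz with values in $[0,1/2]$. By Lemma~\ref{lem-exit} and \eqref{eq-balance},
\[
\frac d{dr}\int u_ru_R=\int F\,\partial_rg_r\le V(r)+Cn^\gamma\|f\|_1.
\]
Take $R=r_i$, integrate over $r\in[r_{i-1},r_i]$, and sum over $i$. Together with \eqref{eq-gain}, this yields
\begin{equation}\label{eq-cross}
\sum_{i=1}^N\int(u_{r_i}-u_{r_{i-1}})\,u_{r_i}\le Cn^\gamma\|f\|_1.
\end{equation}

Finally,
\[
\|u_{r_i}-u_{r_{i-1}}\|_2^2=2\int(u_{r_i}-u_{r_{i-1}})\,u_{r_i}+\|u_{r_{i-1}}\|_2^2-\|u_{r_i}\|_2^2.
\]
When we sum over $i$, the last two terms telescope to at most $\|u_{r_0}\|_2^2\le\|f\|_1$. The theorem now follows from \eqref{eq-cross}. \qed

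\subsection{Proof of Theorem \ref{thm-upper}}

For $0<s<t$, let $\Theta_{[s,t]}$ be the weak type $(1,1)$ constant of $f\mapsto\sup_{s\le r\le t}K_r*|f|$. We first bound $\Theta_{[1,2]}$.

Let $f\in C_c^\infty(\R^d)$ be nonnegative, let $L=\lceil\log_2d\rceil$, and put $r_i=1+i2^{-L}$ for $0\le i\le2^L$. If $r\in[r_{i-1},r_i]$, then $g_r\le(r_i/r)^dg_{r_i}\le e\,g_{r_i}$. Hence $\sup_{1\le r\le2}g_r(x)>e$ implies that $u_{r_i}(x)=1/2$ for some $i$. Since $u_1\le g_1$,
\begin{equation}\label{eq-inclusion}
\Big\{\sup_{1\le r\le2}g_r>e\Big\}\subset\{g_1>1/4\}\cup\Big\{\max_i|u_{r_i}-u_1|\ge1/4\Big\}.
\end{equation}
Each interval $[1,r_i]$ is a union of non-overlapping dyadic subintervals of $[1,2]$, with at most one of each length $2^{-l}$, $0\le l\le L$. The Cauchy--Schwarz inequality gives, pointwise,
\[
\max_i|u_{r_i}-u_1|^2\le(L+1)\sum_{l=0}^L\sum_{p=1}^{2^l}\big|u_{1+p2^{-l}}-u_{1+(p-1)2^{-l}}\big|^2.
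\]
We integrate and apply Theorem~\ref{thm-variation} for each $l$. By \eqref{eq-inclusion} and Markov's inequality,
\[
\Big|\Big\{\sup_{1\le r\le2}g_r>e\Big\}\Big|\le4\|f\|_1+C(L+1)^2n^\gamma\|f\|_1.
\]
Multiplying $f$ by a constant gives the corresponding inequality at every height. If $f_j\to f$ in $L^1$, then $K_r*f_j\to K_r*f$ uniformly in $x$ and in $r\in[1,2]$. The inequality therefore extends to all nonnegative $f\in L^1$, and
\begin{equation}\label{eq-local}
\Theta_{[1,2]}\le Cn^\gamma(\log n)^2.
\end{equation}

We now use the localization theorem of \citet[Theorem 1.1]{naor2010}, in the following special case. Suppose that, in a metric measure space, enlarging the radius of any ball by the factor $1+1/d$ multiplies its measure by at most $5$. Then the weak type $(1,1)$ constant of the centered maximal operator is at most an absolute constant times $1+\sup_{s>0}\Theta_{[s,ds]}$, where $\Theta_{[s,ds]}$ is the constant of that operator with radii restricted to $[s,ds]$. The hypothesis holds for Lebesgue measure and every norm on $\R^d$, since $(1+1/d)^d\le e$.

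The interval $[s,ds]$ is covered by $L$ intervals of the form $[t,2t]$, and $\Theta_{[t,2t]}=\Theta_{[1,2]}$ by dilation. A union bound on the level sets gives $\Theta_{[s,ds]}\le L\,\Theta_{[1,2]}$. With \eqref{eq-local}, this proves $\Theta(B^n)\le Cn^\gamma(\log n)^3$. Parts (a)--(c) follow by inserting into \eqref{eq-gamma} the values $\beta=1/2$, $\beta=1$ and $\beta=1/q$ from Examples~\ref{ex-ball} and~\ref{ex-convex}. \qed

\end{document}
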